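\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\av}{av}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{The critical 2d stochastic heat flow as a multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical two-dimensional stochastic heat flow is a singular random measure, known not to be a Gaussian multiplicative chaos. We prove that it is the multiplicative chaos of the recently constructed critical 2d KPZ field. More generally, we construct its renormalized $q$-th power for every real $q$. We identify this power with the chaos of parameter $q$ of the KPZ field, and with the scaling limit of the $q$-th power of the polymer partition function. As an application, we obtain a law of the iterated logarithm for the mass of small balls and the full logarithmic multifractal spectrum.
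\end{abstract}

\maketitle

\section{Introduction}
\subsection{The model}
Let $\omega(n,x)$, $n\ge1$, $x\in\Z^2$, be independent standard Gaussian variables. Let $(S_n)$ be the simple random walk on $\Z^2$, with transition probabilities $p_n(x)$. For even $N$, the partition function is
\[
W_N(x):=\mathrm E_x\Big[e^{\sum_{n=1}^{N-1}(\beta_N\omega(n,S_n)-\beta_N^2/2)}\Big].
\]
Put $\sigma^2=\sigma_N^2:=e^{\beta_N^2}-1$ and $R_t:=\sum_{n=1}^tp_{2n}(0)=\pi^{-1}\log t+O(1)$. We work in the \emph{critical window}
\begin{equation}\tag{CR}\label{CR}
\sigma_N^2=\frac1{R_N}\Big(1+\frac{\vartheta+o(1)}{\log N}\Big),\qquad\vartheta\in\R .
\end{equation}
Write $[x]$ for the even site closest to $x\in\R^2$. By Caravenna, Sun and Zygouras \cite[Theorems 1.1 and 1.2]{CSZ},
\begin{equation}\label{eq:SHF}
\cZ_N(\dd x):=W_N([\sqrt Nx])\,\dd x\ \xrightarrow{(d)}\ \cZ(\dd x):=2\mathscr Z^\vartheta_{0,1}(\dd x\times\R^2)
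\end{equation}
in the vague topology, where $\mathscr Z^\vartheta$ is the \emph{critical 2d stochastic heat flow} (SHF). (A first moment bound allows one to integrate the endpoint over the whole plane.) The measure $\cZ$ is stationary and its mean is the Lebesgue measure. Its law does not depend on the law of the environment. Times other than $1$ reduce to this one by scaling.

Formally, $\cZ$ is the exponential of the solution of the KPZ equation. However, $\cZ$ is singular \cite{CSZsing}, and it is not the exponential of a Gaussian field \cite{CSZgmc}. One direction of this Cole--Hopf relation was established recently in \cite{KPZ}: the centered logarithm of the mollified SHF converges to a non-Gaussian random distribution, the critical 2d KPZ field. The converse question is whether this field can be exponentiated, and whether the result is $\cZ$. This is not automatic. The field records the behavior of $\cZ$ near Lebesgue-typical points, and those points carry none of the mass.

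A second question goes back to Liu and Zygouras \cite{LZ}. They found that the normalized moments of the mass of a ball of radius $\delta$ grow as powers of $\log(1/\delta)$, and suggested that the SHF is multifractal on a logarithmic scale. The corresponding spectrum was left open.

In this paper we answer both questions, by constructing all real powers of $\cZ$. The main tool is the expansion of moments into successive pair collisions, in the form that Cosco and Nakajima \cite{CN} carried up to the quasi-critical regime of \cite{CCR}. It applies here because a critical polymer is sub-critical or quasi-critical at all times $t\ll N$.

\section{Results}
A \emph{mollifier} is a bounded, compactly supported probability density $\varrho$ on $\R^2$. Set
\[
\varrho_\delta:=\delta^{-2}\varrho(\cdot/\delta),\qquad L(\delta):=\log(1/\delta^2),\qquad\tau(q):=\tfrac12q(q-1).
\]

\subsection{Powers and exponentials}
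\begin{thm}\label{th:powers}
There are random Radon measures $(M^q)_{q\in\R}$, measurable with respect to $\cZ$, with the following property. For every $q\in\R$, every mollifier $\varrho$ and every $f\in C_c(\R^2)$,
\[
L(\delta)^{-\tau(q)}\int f(x)\,(\cZ*\varrho_\delta(x))^q\,\dd x\ \xrightarrow[\delta\to0]{}\ M^q(f)\qquad\text{in $L^p$ for all $p<\infty$.}
\]
Almost surely, $q\mapsto M^q$ is vaguely continuous and every $M^q$ has full support and no atoms. Moreover, $M^0$ is the Lebesgue measure and $M^1=\cZ$.
\end{thm}

Define the random distribution
\begin{equation}\label{eq:h}
\fh:=\lim_{\delta\to0}\Big(\log\cZ*\varrho_\delta+\tfrac12\log L(\delta)\Big).
\end{equation}
Up to an additive constant, this is the KPZ field of \cite{KPZ} at time one with flat data. The existence of the limit is proved again in Section \ref{sec:exp}.

\begin{thm}\label{th:exp}
For every $q\in\R$, every smooth mollifier $\varrho$ and every $f\in C_c(\R^2)$,
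\[
L(\delta)^{-q^2/2}\int f(x)\,e^{q\,\fh*\varrho_\delta(x)}\,\dd x\ \xrightarrow[\delta\to0]{}\ M^q(f)\qquad\text{in $L^p$ for all $p<\infty$.}
\]
In particular, the SHF is the multiplicative chaos of the KPZ field:
\[
\cZ(\dd x)=\lim_{\delta\to0}\frac{e^{\fh*\varrho_\delta(x)}}{\E\big[e^{\fh*\varrho_\delta(x)}\big]}\,\dd x .
\]
\end{thm}
Hence the restrictions of $\fh$ and $\cZ$ to any open set determine each other.

\begin{thm}\label{th:polymer}
Assume \eqref{CR}. Jointly with \eqref{eq:SHF}, and jointly for finitely many $q\in\R$,
\[
(\log N)^{-\tau(q)}\,W_N([\sqrt Nx])^q\,\dd x\ \xrightarrow{(d)}\ M^q(\dd x).
\]
\end{thm}

\begin{rem}
Unlike for log-correlated Gaussian fields, there is no value of $q$ at which the chaos degenerates. Taking expectations in Theorem \ref{th:powers} gives $\E[(\cZ*\varrho_\delta(0))^q]\sim c_qL(\delta)^{\tau(q)}$, where $c_q=\E M^q([0,1]^2)\in(0,\infty)$.
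\end{rem}

\subsection{Multifractality}
Let $\ell(\delta):=\log L(\delta)$.
\begin{thm}\label{th:LIL}
Almost surely, for every $q\in\R$ and $M^q$-almost every $x$, the ratio
\[
\frac{\log\big(\delta^{-2}\cZ(B(x,\delta))\big)-(q-\frac12)\ell(\delta)}{\sqrt{2\ell(\delta)\log\log\ell(\delta)}}
\]
has upper limit $1$ and lower limit $-1$ as $\delta\to0$. In particular, the measures $M^q$ are mutually singular.
\end{thm}
Let $\mathcal H_s$ be the Hausdorff measure with gauge $r^2(\log(1/r))^s$, and define
\[
E_a:=\big\{x:\ \cZ(B(x,\delta))=\delta^2(\log(1/\delta))^{a+o(1)}\text{ as }\delta\to0\big\}.
\]
\begin{cor}\label{cor:spectrum}
Almost surely, for every $a\in\R$ and every non-empty open set $U$,
\[
\mathcal H_s(E_a\cap U)=\begin{cases}0&\text{if }s<\frac12(a+\frac12)^2,\\[2pt]\infty&\text{if }s>\frac12(a+\frac12)^2.\end{cases}
\]
\end{cor}

\subsection{Estimates across scales}
All the results above follow from one estimate. A square of \emph{level} $m$ is a half-open dyadic square of side $2^{-m}$, and $Q_m(x)$ is the one containing $x$. We write $\av_Q$ for the Lebesgue average over $Q$. With $\cZ_\infty:=\cZ$, set
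\[
u_m(x):=4^m\cZ_N(Q_m(x)).
\]
Fix $c_0\ge2$. A probability density is \emph{$m$-admissible at $x$} if it is bounded by $c_04^m$ and supported in $B(x,c_02^{-m})$.

\begin{thm}\label{th:main}
Assume \eqref{CR}. For all $p\ge2$ and $c_0\ge 2$ there is $C$ such that the following holds for $N\in2\mathbb N\cup\{\infty\}$ and $1\le m\le n\le m+m^{3/4}$ with $4^n\le N$.
\begin{enumerate}
\item[(i)] If $\varphi$ is $m$-admissible, then $\|\cZ_N(\varphi)\|_p+\|1/\cZ_N(\varphi)\|_p\le Cm^C$.
\item[(ii)] If $\varphi,\varphi'$ are $m$-admissible at the same point, then
\[
\|\cZ_N(\varphi)/\cZ_N(\varphi')-1\|_p\le Cm^{-2/5}.
\]
\item[(iii)] The ratio $v:=u_n/u_m$ satisfies $\|v(x)-1\|_p\le Cm^{-1/8}$ and $\|1/v(x)\|_p\le C$. For every square $Q$ of level $m$,
\[
\big\|\av_Q[(v-1)^2]-\log(n/m)\big\|_p\le Cm^{-1/2}.
\]
\end{enumerate}
\end{thm}

\subsection{Comparison with related works}
The exponent $\tau(q)$ was obtained for integer $q\geq2$ in \cite{LZ}. Fractional moments are studied in \cite{Hu,BTZ}, and bounds on negative moments are given in \cite{LX}. Gu and Tsai \cite{GT} proved that the logarithm of the mass near a fixed point is asymptotically Gaussian, which is the distributional counterpart of the case $q=0$ of Theorem \ref{th:LIL}. The logarithmic concentration of the mass of $\cZ$ is the subject of Ganguly and Nam \cite{GN}, and we claim no priority for the first order term when $q\in\{0,1\}$. A renormalized square of the SHF, integrated in time, appears as a quadratic variation in \cite{Na}. To our knowledge, the measures $M^q$ for general $q$, their identification as exponentials of $\fh$, the law of the iterated logarithm and the spectrum are new.

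The proof borrows several ideas. The resummation of consecutive collisions of a pair, the backward summation of diagrams and the running coupling are taken from \cite[Sections 3 and 4]{CN}, which builds on \cite{CSZmom,CZ}. We need centered moments for rough initial laws, which the statements of \cite{CN} do not cover, so we redo the expansion. Geometric time blocks are used in \cite{GT}. An estimate related to Proposition \ref{prop:forget} is proved in \cite{CNZ} by a swapping argument. It carries a factor $e^{C(\log\log N)^2}$, whereas we need uniformity in $N$. Negative moments come from Chen's theorem \cite{Ch}, as in \cite{LX,CNZ}. Studying a singular measure through its dyadic martingale is in the spirit of Makarov \cite{Ma}.

\subsection{Notation}
Let $\eta(n,x):=e^{\beta_N\omega(n,x)-\beta_N^2/2}-1$, so that $\E\eta^2=\sigma^2$ and $\|\eta\|_p\le C_p\sigma$. Let $P_n$ be the transition kernel of the walk, $P:=P_1$, and
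\[
Z_{s,t}(x,y):=\mathrm E\Big[\prod_{n=s+1}^t(1+\eta(n,S_n))\mathbf 1_{S_t=y}\,\Big|\,S_s=x\Big],\qquad Z_t:=Z_{0,t}.
\]
Measures on $\Z^2$ are finitely supported in one parity class. For such $\nu$ we write $\nu_n:=\nu Z_n$, and $\nu1$ for the total mass. The \emph{running coupling} $\eps_t$ is defined by
\begin{equation}\label{eq:eps}
b_t:=\frac1{1-\sigma^2R_t},\qquad\eps_t^2:=\frac{\sigma^2b_t}\pi=\frac1{\log(N/t)+O(1)},\qquad1\le t\le cN,
\end{equation}
where the last equality follows from \eqref{CR}.

For signed $\nu$, define the non-negative quadratic forms
\begin{gather*}
I_u(\nu):=\|\nu P_u\|_{\ell^2}^2=\sum_{x,y}\nu(x)\nu(y)p_{2u}(x-y),\\
\cE(\nu):=\sum_{u\ge1}u^{-1/2}I_u(\nu),\qquad G_t(\nu):=\sum_{u=1}^t(t/u)^{1/4}I_u(\nu).
\end{gather*}
Note that $I_u(\nu)$ is non-increasing in $u$.

We often use the identity
\begin{equation}\label{eq:mild}
\nu_n-\nu P_n=\sum_{i=1}^n\sum_y(\nu_{i-1}P)(y)\,\eta(i,y)\,\delta_yP_{n-i}.
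\end{equation}
If $c_{i,y}$ are predictable with values in a Hilbert space, then for $a\ge1$,
\begin{equation}\label{eq:BDG}
\Big\|\sum_{i,y}\eta(i,y)c_{i,y}\Big\|_{2a}^2\asymp\Big\|\sigma^2\sum_{i,y}|c_{i,y}|^2\Big\|_a ,
\end{equation}
with constants depending only on $a$. This is the Burkholder--Rosenthal inequality \cite{Bu,Pi}. Its jump term is absorbed because, by the Marcinkiewicz--Zygmund inequality, the conditional $2a$-th moment of the $i$-th increment is at most $C(\sigma^2\sum_y|c_{i,y}|^2)^a$.

\subsection{Description of the proof}
The sequence $u_m(x)$ is a martingale in $x$ under the Lebesgue measure. Theorem \ref{th:main} says that its relative increments are small, with an almost deterministic quadratic variation $\dd m/m$. It therefore behaves as a geometric Brownian motion at time $\log m$, and $m^{-\tau(q)}u_m^q$ is almost a martingale for every $q$.

The measure $M^q$ lives on a proportion $m^{-q^2/2+o(1)}$ of the squares of level $m$. The description above must thus hold outside events whose probability is smaller than every power of $m$. This is why we need all $L^p$ norms.

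To prove Theorem \ref{th:main}, we follow the endpoint law of the polymer along the times $4^{-k}N$, where $\eps^2$ is of order $1/k$. The collision expansion shows that this law remains spread out on its diffusive scale. A second moment computation then shows that it forgets its initial condition quickly.

\subsection{Structure of the paper}
Section \ref{sec:expansion} contains the expansion, and Section \ref{sec:endpoint} applies it to the endpoint law. Theorem \ref{th:main} is proved in Section \ref{sec:main} and the other results in Section \ref{sec:results}. Section \ref{sec:discussion} lists open questions, and the appendix collects standard estimates. The constants $c,C$ may depend on $\vartheta$, $c_0$ and the order of the moments, but not on $N$ or on the scale.

\section{Expansion into successive collisions}\label{sec:expansion}
\begin{prop}\label{prop:bracket}
For every $a\ge1$ there are $c,C>0$ such that the following holds. Let $t\le cN$ and $\nu\ge0$, and let $\theta>0$ satisfy $|\log\theta(x)-\log\theta(y)|\le|x-y|/\sqrt t$. Then
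\[
\Big\|\sigma^2\sum_{n=1}^t\sum_y\theta(y)^2(\nu_{n-1}P)(y)^2\Big\|_a\le C\eps_t^2\,G_t(\theta\nu).
\]
\end{prop}

We may take $a$ to be an integer, and we write $\eps=\eps_t$. To localize in space, we use tilted walks. For $|\lambda|\le4/\sqrt t$, let $\Phi:=\mathrm E_0e^{\lambda\cdot S_1}$ and $p^\lambda_n(x):=\Phi^{-n}e^{\lambda\cdot x}p_n(x)$. By \eqref{eq:rw} and symmetry, for $1\le n\le t$,
\begin{gather*}
1\le\Phi^n\le C,\qquad p_n^\lambda(x)\le Cn^{-1}e^{-c|x|^2/n},\\
\sum_xp_n^\lambda(x)^2\le\sum_xp_n(x)^2\cosh(2\lambda\cdot x)\le p_{2n}(0)+C/t.
\end{gather*}
Let $U$ be the renewal measure of the weights $\sigma^2\sum_xp^\lambda_n(x)^2$, with $U(0)=1$. For small $\eps$,
\begin{equation}\label{eq:U}
\sum_{j\le t}U(j)\le\frac1{1-\sigma^2(R_t+C)}\le2b_t .
\end{equation}

\begin{lem}\label{lem:diagram}
Let $Y$ be the partition function at time $t\le cN$ of the tilted walk started from a probability measure $\mu$. Then
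\[
\E(Y-1)^{2a}\le C\eps^{2a}g,\qquad g:=\sum_{x,y}\mu(x)\mu(y)\Big(\frac{\sqrt t}{1+|x-y|}\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
A \emph{collision} $\pi$ is a non-empty family of disjoint subsets of $\{1,\dots,2a\}$, called blocks, each of size at least two. Let $|\pi|$ be the number of walks involved. We call $\pi$ a \emph{pair} if $|\pi|=2$.

Expand $Y-1$ as a polynomial in $\eta$, raise it to the power $2a$ and take the expectation. The result is bounded by a sum over times $1\le n_1<n_2<\dots\le t$ and over collisions at these times, in which each of the $2a$ walks appears at least once. Each term is the probability that the walks of every block meet at the prescribed time. It is multiplied by $\sigma^2$ for each pair and by $(C\sigma)^{|\pi|}$ for each other collision.

Group every maximal run of the same pair into one \emph{stretch}. Any other collision is a stretch by itself. Let $\pi_1,\dots,\pi_k$ be the types of the stretches. Let $u_r\ge1$ be the gap between stretches $r-1$ and $r$, with $u_1=n_1$.

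We sum over the meeting sites, from the last stretch backwards. In a pair stretch of duration $j$, all collisions but the first give $U(j)$. For the first collision of stretch $r\ge2$, a block $B$ gives
\[
\sum_x\prod_{i\in B}p^\lambda_{d_i}(x-y_i)\le\prod_{i\in B\setminus\{i_0\}}\frac C{d_i}\qquad\text{for any }i_0\in B.
\]
Here $y_i$ is the site of the previous collision of walk $i$ (or its starting point), and $d_i\ge u_r$ is the time elapsed since then. If $\pi_{r-1}$ is a pair, then some walk of $\pi_r$ is not in $\pi_{r-1}$, and this walk has $d_i\ge u_r+u_{r-1}$. If $\pi_r$ is not a pair, the products contain at least two factors in total. The first collision of stretch $r$ therefore gives at most
\[
K_r(u_{r-1},u_r):=\frac C{u_r+u_{r-1}\mathbf 1_{|\pi_{r-1}|=2}}\;u_r^{-\mathbf 1_{|\pi_r|>2}}.
\]
This bound depends neither on the earlier sites nor on the durations of the stretches. For $r=1$, we also average over the starting points and obtain at most
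\[
K_1(u_1):=C\,u_1^{-1-\mathbf 1_{|\pi_1|>2}}\sum_{x,y}\mu(x)\mu(y)e^{-c|x-y|^2/u_1}.
\]
We now sum over the durations. By \eqref{eq:U} and $\sigma^2\le\sigma^2b_t=\pi\eps^2$, each stretch then carries a factor at most $(C\eps)^{|\pi_r|}$.

It remains to sum over the gaps. Let $f_r(u):=(t/u)^{1/4}$ if $\pi_r$ is a pair, and $f_r(u):=t^{1/4}$ otherwise. Then $f_r\ge1$ on $[1,t]$. We have $\sum_{u\ge1}u^{-1/4}(u+u')^{-1}\le C(1+u')^{-1/4}$ for $u'\ge0$, and $u^{-1}\le u^{-1/4}$. Hence, whatever the types,
\[
\sum_{u\le t}K_r(u',u)f_r(u)\le Cf_{r-1}(u'),\qquad\sum_{u\le t}K_1(u)f_1(u)\le Cg.
\]
A sequence of types thus contributes at most $g\prod_r(C\eps)^{|\pi_r|}$. There are finitely many types, and $\sum_r|\pi_r|\ge2a$. For small $\eps$, the sum over all sequences is at most $C\eps^{2a}g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bracket}]
Tile the plane by half-open squares $Q$ of side $\sqrt t$. Choose a site $z_Q$ in each, and let $\nu^Q:=\nu\mathbf 1_Q$. The martingale $\Phi^{-n}\sum_ye^{\lambda\cdot(y-z_Q)}\nu^Q_n(y)$ is the tilted partition function started from a measure comparable to $\nu^Q$.

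For a probability measure $\mu$ on $Q$, we have $c\le g\le CG_t(\mu)$ by \eqref{eq:kernels}, and so $g^{1/a}\le CG_t(\mu)$. Lemma \ref{lem:diagram}, \eqref{eq:BDG} and homogeneity give
\[
\Big\|\sigma^2\sum_{n\le t}\sum_ye^{2\lambda\cdot(y-z_Q)}(\nu^Q_{n-1}P)(y)^2\Big\|_a\le C\eps^2G_t(\nu^Q).
\]
By summing over the four vectors $\lambda=\pm4e_i/\sqrt t$, we may replace the weight by $e^{3|y-z_Q|/\sqrt t}$. By the Cauchy--Schwarz inequality,
\[
\theta(y)^2(\nu_{n-1}P)(y)^2\le C\sum_Q\theta(z_Q)^2e^{3|y-z_Q|/\sqrt t}(\nu^Q_{n-1}P)(y)^2.
\]
We conclude by Minkowski's inequality, since $\sum_Q\theta(z_Q)^2G_t(\nu^Q)\le CG_t(\theta\nu)$.
\end{proof}

\section{Estimates on the endpoint law}\label{sec:endpoint}
\subsection{One time block}
\begin{lem}\label{lem:step}
For every $p\ge2$ there are $c,C>0$ such that the following holds. Let $t/2\le n\le t\le cN$ and let $\nu$ be a probability measure. Put $\Gamma:=1+\sqrt t\,\cE(\nu)$ and $\theta(y):=e^{|y|/\sqrt t}$. Then
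\begin{align*}
\|\nu_n1-1\|_p&\le C\eps_t\Gamma^{1/4},&\|1/\nu_n1\|_p&\le C(1+\log\Gamma)^C,\\
\|\nu_n(\theta)\|_p&\le C\nu(\theta^2)^{1/2}\Gamma^{1/4},&\|\sqrt t\,\cE(\nu_n)\|_p&\le C\Gamma^{1/2}.
\end{align*}
\end{lem}
\begin{proof}
The two bounds on the left follow from \eqref{eq:mild}, \eqref{eq:BDG}, Proposition \ref{prop:bracket} and \eqref{eq:CS}, because $P_j\theta\le C\theta$ for $j\le t$.

Split the sum $\sum_{u\le t}I_u(\nu)$ at $t/\Gamma^2$. The first part is at most $\sqrt t\,\cE(\nu)/\Gamma\le1$, and in the second we use $I_u(\nu)\le C/u$. The sum is thus at most $C(1+\log\Gamma)$. Lemmas \ref{lem:second} and \ref{lem:neg} now give the bound on $1/\nu_n1$.

For the last bound, write $G:=G_t(\nu)\le C\Gamma^{1/2}$ and $A_j:=\sigma^2\sum_{i\le j}I_1(\nu_{i-1})$, with $A_j=0$ for $j\le0$. Let $B<\infty$ be the smallest constant such that
\[
\|I_u(\nu_j)\|_p\le Bu^{-1}(u/j)^{3/4}\qquad\text{for all }1\le u\le j\le t.
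\]
For $w\le j/2$, Proposition \ref{prop:bracket} applied from time $j-w$ gives
\[
\|A_j-A_{j-w}\|_p\le C\eps_t^2\sum_{u\le w}(w/u)^{1/4}\|I_u(\nu_{j-w})\|_p\le C\eps_t^2B(w/j)^{3/4}.
\]
For $w>j/2$, we use $\|A_j\|_p\le C\eps_t^2G$ instead. By \eqref{eq:mild} and \eqref{eq:BDG} in $\ell^2$,
\begin{align*}
\|I_u(\nu_j-\nu P_j)\|_p&\le C\Big\|\sum_{i\le j}\frac{A_i-A_{i-1}}{j-i+u}\Big\|_p
\le C\sum_{w\in\{u,2u,4u,\dots\}}\frac{\|A_j-A_{j-w}\|_p}w\\
&\le C\eps_t^2(B+G)\,u^{-1}(u/j)^{3/4}.
\end{align*}
Also $I_u(\nu P_j)\le I_j(\nu)\le G/j$. Hence $B\le CG+C\eps_t^2B$, and $B\le CG$ if $c$ is small. Summing over $u\le n$, and using $I_u(\nu_n)\le C(\nu_n1)^2/u$ for $u>n$, we obtain the claim.
\end{proof}

\subsection{Iteration over scales}
Let $t_k:=\lfloor4^{-k}N\rfloor$. By \eqref{eq:eps}, $\eps_{t_k}^{-2}=k\log4+O(1)$. Let $\varphi$ be $n$-admissible, with $4^n\le N$. After translating by an even site and enlarging $c_0$, we may assume that it is admissible at the origin.

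Let $\chi$ be the image of $\varphi(x)\dd x$ under $x\mapsto[\sqrt Nx]$. It is bounded by $C/t_n$ and supported in $B(0,C\sqrt{t_n})$. For $k\le n$, set
\[
Y_k=Y_k^\varphi:=\chi Z_{t_k}1,\qquad\mu_k:=\frac{\chi Z_{t_k}}{Y_k},\qquad V_k:=\sqrt{t_k}\,\cE(\mu_k)+\sum_y\mu_k(y)e^{|y|/\sqrt{t_k}},
\]
and put $Y_{n+1}:=1$. Then
\begin{equation}\label{eq:factor}
\cZ_N(\varphi)=Y_k\cdot\mu_kZ_{t_k,N-1}1 .
\end{equation}

\begin{lem}\label{lem:chain}
Let $p\ge2$ and $n\ge n_0(p)$. For $n/4\le k\le n$ and $k\le j\le n+1$,
\[
\|V_k\|_p+\|Y_k\|_p+\|1/Y_k\|_p\le C,\qquad\|Y_k-Y_j\|_p\le C\sqrt{(j-k)/n}.
\]
Moreover, $\|\cZ_N(\varphi)\|_p+\|1/\cZ_N(\varphi)\|_p\le Cn^C$.
\end{lem}
\begin{proof}
Let $k_0=k_0(p)$ be large and $k_0\le k<n$. Apply Lemma \ref{lem:step} on $(t_{k+1},t_k]$, conditionally on the past. Since $4t_{k+1}\le t_k\le7t_{k+1}$, both $\Gamma$ and $\mu_{k+1}(\theta^2)$ are at most $CV_{k+1}$. The conditional $L^{6p}$ norms of $Y_k/Y_{k+1}$ and of $V_k$ are therefore at most $CV_{k+1}^{1/4}$ and $CV_{k+1}^{4/5}$, respectively.

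For $r\in\{0,p\}$, let $x_k:=\E[Y_k^rV_k^{3p}]/\E[Y_k^r]$. We have $r/4+12p/5\le\frac9{10}\cdot3p$ and $\E Y_k^r\ge\E Y_{k+1}^r$. Jensen's inequality then gives $x_k\le Cx_{k+1}^{9/10}$. Lemma \ref{lem:step} on $(0,t_n]$ gives $x_n\le C$ and $\|Y_n-1\|_p\le Cn^{-1/2}$. Hence $x_k\le C$ for $k_0\le k\le n$.

The case $r=0$ bounds $V_k$. The case $r=p$, together with Lemma \ref{lem:step}, gives
\[
\|Y_k-Y_{k+1}\|_p\le Ck^{-1/2}\|Y_{k+1}V_{k+1}^{1/4}\|_p\le Ck^{-1/2}\|Y_{k+1}\|_p .
\]
By Burkholder's inequality, $\|Y_k\|_p^2\le C+C\sum_{j=k+1}^n\|Y_j\|_p^2/j$. Gr\"onwall's lemma yields $\|Y_k\|_p\le C(n/k)^C$. The bound on $Y_k-Y_j$ follows from Burkholder's inequality again.

Now let $t:=t_{k_0}$, and cut $(t,N-1]$ into a bounded number of intervals with lengths in $[t/2,t]$. By Lemma \ref{lem:step} and homogeneity, each interval multiplies the $L^p$ norm of $\nu1+(\sqrt t\,\cE(\nu))^{1/2}$ by at most $C$. For $\nu=\chi Z_t$, this norm is at most $2\|Y_{k_0}V_{k_0}^{1/2}\|_p\le Cn^C$. Thus $\|\cZ_N(\varphi)\|_p\le Cn^C$. The negative moments follow from Lemma \ref{lem:neg}.
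\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}
\subsection{Loss of memory}
\begin{prop}\label{prop:forget}
Let $\varphi,\varphi'$ be admissible at the same point, at levels $n,n'\in[m,2m]$ with $4^n,4^{n'}\le N$. For every $p\ge2$ and all large $m$,
\[
\Big\|\frac{\cZ_N(\varphi)/Y_m^\varphi}{\cZ_N(\varphi')/Y_m^{\varphi'}}-1\Big\|_p\le Cm^{-2/5}.
\]
\end{prop}
\begin{proof}
Primes refer to $\varphi'$. Fix an integer $B$, and let $d:=\lceil B\log_4m\rceil$ and $K:=4^d\ge m^B$. For $0\le i\le B$, set
\[
k_i:=m-id,\qquad s_i:=t_{k_i},\qquad\zeta_i:=\mu_{k_i}-\mu'_{k_i}.
\]
Let $\Omega_i$ be the event that, for all $j\le i$,
\[
V_{k_j}+V'_{k_j}\le m\qquad\text{and}\qquad|Y_{k_j}/Y_m-1|+|Y'_{k_j}/Y'_m-1|\le m^{-2/5}.
\]
By Lemma \ref{lem:chain}, $\PP(\Omega_B^c)=O(m^{-A})$ for every $A$.

Consider the Hilbert seminorms
\[
|\zeta|_*^2:=\sum_{u\ge1}I_u(\zeta),\qquad|\zeta|_i^2:=\sum_{s_i/K^2<u\le Ks_i}I_u(\zeta).
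\]
Every probability measure $\mu$ has $|\mu|_i^2\le C\log m$. Since $\zeta_i$ has mass zero, \eqref{eq:rw} gives $I_u(\zeta_i)\le Cms_i/u^2$ on $\Omega_i$. We also have $\sqrt{s_i}\,\cE(\zeta_i)\le2m$ there. Hence, on $\Omega_i$,
\begin{equation}\label{eq:tails}
\sum_{u\le s_i/K^2}I_u(\zeta_i)+\sum_{u\ge Ks_i/2}I_u(\zeta_i)\le Cm/K\le Cm^{1-B}.
\end{equation}

Write $Z:=Z_{s_i,s_{i+1}}$ and $w:=s_{i+1}-s_i\ge Ks_i/2$. Then
\[
\frac{Y_{k_{i+1}}}{Y_{k_i}}\,\zeta_{i+1}=\zeta_iP_w+\zeta_i(Z-P_w)-(\zeta_iZ1)\,\mu'_{k_{i+1}}.
\]
On $\Omega_i$, the first term satisfies $|\zeta_iP_w|_{i+1}^2\le Cm^{1-B}$ by \eqref{eq:tails}. For each of the other two terms, the conditional expectation of $|\cdot|_{i+1}^2$ given the environment up to time $s_i$ is at most
\[
C\log m\cdot\Var(\zeta_iZ1\mid\zeta_i)\le C\,\frac{\log m}m\,|\zeta_i|_*^2 .
\]
Here we used \eqref{eq:mild} for the second term, $\zeta_i1=0$ for the third, and Lemma \ref{lem:second}.

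On $\Omega_{i+1}$ we have $Y_{k_{i+1}}/Y_{k_i}\ge1/2$. Using \eqref{eq:tails} at step $i+1$, we find that $x_i:=\E[|\zeta_i|_*^2\mathbf 1_{\Omega_i}]$ satisfies
\[
x_0\le C\log m,\qquad x_{i+1}\le Cm^{1-B}+C\,\frac{\log m}m\,x_i .
\]
Therefore $x_B\le Cm^{1-B}$.

Let $X:=\cZ_N(\varphi)/Y_{k_B}$ and define $X'$ likewise. By \eqref{eq:factor}, $X-X'=\zeta_BZ_{s_B,N-1}1$. Lemma \ref{lem:second} gives $\E[(X-X')^2\mathbf 1_{\Omega_B}]\le Cx_B$. By Lemma \ref{lem:chain}, $\|1/X'\|_2\le Cm^{C_1}$, with $C_1$ independent of $B$. Consequently,
\[
\PP\big(\Omega_B,\ |X/X'-1|>1/m\big)\le Cm^{1+C_1+(1-B)/2}.
\]
On $\Omega_B\cap\{|X/X'-1|\le1/m\}$, the ratio in the statement is $1+O(m^{-2/5})$. Its $L^{2p}$ norm is bounded by a power of $m$ that does not depend on $B$. We conclude by taking $B$ large.
\end{proof}

\subsection{Conclusion}
It suffices to treat finite $N$. Indeed, $\cZ_N$ and $\cZ$ both have Lebesgue mean, so \eqref{eq:SHF} extends to finite families of bounded, compactly supported measurable test functions. Fatou's lemma then gives (i) for $N=\infty$. In particular the limiting masses are positive, and (ii) and (iii) pass to the limit in the same way.

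Part (i) is contained in Lemma \ref{lem:chain}. (For $m<n_0$ we enlarge $c_0$, and the finitely many $N<4^{n_0}$ only affect $C$.) For bounded $m$, (ii) and (iii) follow from (i), so let $m$ be large. Part (ii) follows from Proposition \ref{prop:forget} and Lemma \ref{lem:chain}.

We turn to (iii). Let $k:=\min(n,m+2\lceil\log_2m\rceil)$. For $x\in Q$, let $Y(x):=Y_k^\varphi$, where $\varphi$ is the uniform density on $Q_n(x)$. Apply Proposition \ref{prop:forget} to $\varphi$ and the uniform density on $Q$, in both orders. With Lemma \ref{lem:chain}, we get
\[
\|v(x)-Y(x)\|_p\le Cm^{-2/5},\qquad\|Y(x)-1\|_p\le Cm^{-1/8},\qquad\|1/v(x)\|_p\le C .
\]
This proves the first two claims. It also gives $\|(v(x)-1)^2-(Y(x)-1)^2\|_p\le Cm^{-1/2}$. It remains to show that
\begin{equation}\label{eq:LLN}
\big\|\av_Q[(Y-1)^2]-\log(n/m)\big\|_p\le Cm^{-1/2}.
\end{equation}
If $k=n$, both terms are $O(m^{-1}\log m)$ in $L^p$. We thus assume $k<n$.

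We first compute the mean. We have $\sum_{u\le t_n}I_u(\chi)\le C$. For $u>t_n$, \eqref{eq:rw} gives $I_u(\chi)=p_{2u}(0)+O(t_n/u^2)$. In the variance formula of Lemma \ref{lem:second}, we have $\sigma^2w_{t_k-u}=\pi/(k\log4)+O(m^{-2})$ for $u\le t_k/2$, and the remaining $u$ contribute $O(1/m)$. Hence
\[
\E(Y(x)-1)^2=\frac{n-k}k+O(1/m)=\log(n/m)+O(m^{-1/2}).
\]

For the fluctuations, let $\tilde Y(x)\le Y(x)$ be the contribution of the paths that stay within $m\sqrt{t_k}$ of their starting point. Then $\E[Y-\tilde Y]\le Ce^{-cm^2}$. Since $Y$ is bounded in $L^{2p}$, interpolation gives $\|Y-\tilde Y\|_p\le Ce^{-cm^2}$.

The variable $\tilde Y(x)$ depends only on the environment within rescaled distance $Cm2^{-k}\le C2^{-m}/m$ of $x$. Cut $Q$ into $m^2$ equal squares. The averages of $(\tilde Y-1)^2$ over these squares are bounded in $L^p$, and they split into a bounded number of independent families. By the Marcinkiewicz--Zygmund inequality, $\av_Q[(\tilde Y-1)^2]$ is within $C/m$ of its mean in $L^p$. This proves \eqref{eq:LLN}.\qed

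\section{Proof of the main results}\label{sec:results}
From now on we use only Theorem \ref{th:main}. Let $L_m:=m\log4$ and
\[
h_m:=\log u_m+\tfrac12\log L_m,\qquad D_m^q:=L_m^{-\tau(q)}u_m^q=L_m^{-q^2/2}e^{qh_m}.
\]
These functions are constant on squares of level $m$. Fix $q_0\ge2$, on which constants may now depend.

Consider random variables indexed by a level $m$, and possibly by $N$, a square or a point. We call them \emph{tempered} if, for every $p$, their $L^p$ norm is at most $C_pm^{C_p}$. We call them \emph{negligible} if it is $O(m^{-A})$ for all $p$ and $A$, and we write $\cN_m$ for any non-negative negligible variable. We use the following facts.
\begin{itemize}
\item Averages of negligible variables, sums $\sum_{n\ge m}\cN_n$, and products of a negligible and a tempered variable are negligible.
\item If $\|X\|_p\le C_pm^{-\alpha}$ for all $p$, and $\alpha'<\alpha$, then $\mathbf 1\{|X|>m^{-\alpha'}\}$ is negligible. In particular, $|X|\le m^{-\alpha'}+\cN_m$.
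\item By Theorem \ref{th:main}(i), $h_m$ and $\sup_{|q|\le q_0}(D^q_m+1/D_m^q)$ are tempered.
\end{itemize}

\subsection{An approximate martingale}
\begin{prop}\label{prop:mart}
Let $Q$ have level $m$. There is $\cN_m$ such that, for all $|q|\le q_0$ and all $n\ge m$ with $4^n\le N$,
\begin{align}
|\av_QD_n^q-D_m^q(Q)|&\le Cm^{-1/12}D_m^q(Q)+\cN_m,\label{eq:martD}\\
|\av_Qh_n-h_m(Q)|&\le Cm^{-1/12}+\cN_m.\label{eq:marth}
\end{align}
\end{prop}
\begin{proof}
First let $n\le m+m^{3/4}$ and $v=u_n/u_m$. By Taylor's formula,
\[
|v^q-1-q(v-1)-\tau(q)(v-1)^2|\le C|v-1|^3(v^{q_0+3}+v^{-q_0-3}),
\]
and the same bound holds for $|\log v-(v-1)+\frac12(v-1)^2|$. We have $\av_Qv=1$ and $(n/m)^{\tau(q)}=1+\tau(q)\log(n/m)+O(m^{-1/2})$. By Theorem \ref{th:main}(iii), every $L^p$ norm of
\[
\sup_{|q|\le q_0}\big|(m/n)^{\tau(q)}\av_Q[v^q]-1\big|+\big|\av_Q[\log v]+\tfrac12\log(n/m)\big|
\]
is $O(m^{-3/8})$. This gives \eqref{eq:martD} and \eqref{eq:marth} with $m^{-1/3}$ in place of $Cm^{-1/12}$. Summing the negligible terms over $n$ makes them independent of $n$ in this range.

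For general $n$, let $m_0:=m$ and $m_{i+1}:=m_i+\lfloor m_i^{3/4}\rfloor$. Then $\sum_im_i^{-1/3}\le Cm^{-1/12}$. Averaging the previous estimate over the squares of level $m_i$ in $Q$, we see that $a_j:=\av_QD^q_j$ satisfies
\[
|a_j-a_{m_i}|\le m_i^{-1/3}a_{m_i}+\cN_{m_i}\qquad\text{for }m_i\le j\le m_{i+1}.
\]
Hence $\sup_ja_j\le C(a_m+\sum_i\cN_{m_i})$, and \eqref{eq:martD} follows by summing over $i$. The same summation gives \eqref{eq:marth}.
\end{proof}

\subsection{Proofs of Theorems \ref{th:powers} and \ref{th:polymer}}
Take $N=\infty$ and fix a dyadic square $Q_0$ of level $j$. By \eqref{eq:martD}, $\sup_{n\ge j,|q|\le q_0}\av_{Q_0}D^q_n$ has all moments. Averaging \eqref{eq:martD} over the squares of level $m$ in $Q_0$ shows that $\av_{Q_0}D_n^q$ is a Cauchy sequence, uniformly in $|q|\le q_0$, almost surely and in every $L^p$.

Approximate $f\in C_c(\R^2)$ uniformly by dyadic step functions. We find that $D^q_n(x)\dd x$ converges vaguely, in the same senses, to a measure $M^q$ which is continuous in $q$. Clearly $M^0$ is the Lebesgue measure and $M^1=\cZ$.

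By \eqref{eq:martD}, the supremum over $|q|\le q_0$ of the $M^q$-mass of the open $2^{-m}$-neighborhood of a given segment has expectation $O(2^{-m}m^C)$. So no $M^q$ charges a dyadic line, and \eqref{eq:martD} passes to the limit:
\begin{equation}\label{eq:local}
|4^mM^q(Q)-D_m^q(Q)|\le Cm^{-1/12}D_m^q(Q)+\cN_m,\qquad|q|\le q_0 .
\end{equation}
There are no atoms, because $\E\sum_Q\sup_{|q|\le q_0}M^q(Q)^2\le C4^{-m}m^C$, where $Q\subset Q_0$ runs over the squares of level $m$.

Call a square $Q$ of level $m$ \emph{good} if
\begin{equation}\label{eq:good}
\tfrac12\le\frac{4^mM^q(Q)}{D^q_m(Q)}\le2\quad\text{for all }|q|\le q_0,\qquad\text{and}\qquad\cZ(9Q)\le162\,\cZ(Q).
\end{equation}
Here $9Q$ is the concentric square with nine times the side. By \eqref{eq:local} and Theorem \ref{th:main}(ii), the indicator that $Q$ is not good is negligible. Almost surely, every non-empty open set then contains a good square, so each $M^q$ has full support.

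Now let $2^{-m-1}<\delta\le2^{-m}$. The density $\varrho_\delta(x-\cdot)$ is $m$-admissible at $x$, and $L(\delta)/L_m=1+O(1/m)$. Theorem \ref{th:main}(ii) gives
\begin{equation}\label{eq:compare}
\big|L(\delta)^{-\tau(q)}(\cZ*\varrho_\delta(x))^q-D^q_m(x)\big|\le m^{-1/3}D^q_m(x)+\cN_m(x).
\end{equation}
Integrating against $|f|$ completes the proof of Theorem \ref{th:powers}.

For finite $N$, let $n:=\lfloor\log_4N\rfloor$. We have $W_N([\sqrt Nx])=\cZ_N(\varphi)$, where $\varphi$ is the uniform density on the lattice cell of $x$. This density is $n$-admissible at $x$. As in \eqref{eq:compare}, we may therefore replace $(\log N)^{-\tau(q)}W_N^q$ by $D_n^q$. By \eqref{eq:martD} and the uniform continuity of $f$,
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\E\Big|\int f\,(D_n^q-D_m^q)\Big|=0.
\]
For fixed $m$, the integral $\int fD^q_m$ is a continuous function of finitely many positive masses $\cZ_N(Q)$. It thus converges jointly with \eqref{eq:SHF}. Letting $m\to\infty$ proves Theorem \ref{th:polymer}.\qed

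\subsection{Proof of Theorem \ref{th:exp}}\label{sec:exp}
Let $f$ be Lipschitz with compact support, and let $j\le n\le2j$. Approximate $f$ by a step function of level $j$ and use \eqref{eq:marth}. This gives
\begin{equation}\label{eq:hCauchy}
\Big\|\int f\,(h_n-h_j)\Big\|_p\le C|S_j|\big(\|f\|_\infty j^{-1/12}+\mathrm{Lip}(f)\,2^{-j}j^C\big),
\end{equation}
where $S_j$ is the union of the squares of level $j$ that meet the support of $f$. Hence $\fh(f):=\lim_n\int fh_n$ exists in every $L^p$. This linear map is continuous on test functions, so it has a version that is a random distribution. By Theorem \ref{th:main}(ii), it is also the limit in \eqref{eq:h}, and it is therefore stationary.

Let $2^{-m-1}<\delta\le2^{-m}$. Set $j_i:=2^i(m+\lfloor m^{3/4}\rfloor)$ and $T_i:=h_{j_i}*\varrho_\delta(x)$. For $f=\varrho_\delta(x-\cdot)$ and $j\ge j_0$, the right-hand side of \eqref{eq:hCauchy} is at most $C(j^{-1/12}+2^{m-j}j^C)\le Cj^{-1/12}$. Thus $\|T_{i+1}-T_i\|_p\le Cj_i^{-1/12}$. Parts (ii) and (iii) of Theorem \ref{th:main} give $\|T_0-h_m(x)\|_p\le Cm^{-1/8}$. Therefore
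\begin{equation}\label{eq:hlocal}
\|\fh*\varrho_\delta(x)-h_m(x)\|_p\le Cm^{-1/12}.
\end{equation}

We also need exponential moments. Let $J$ be the smallest index such that $|T_{i+1}-T_i|\le j_i^{-1/24}$ for all $i\ge J$. Then $|\fh*\varrho_\delta(x)-T_J|\le C$, and $\PP(J=i)\le C_Aj_i^{-A}$ for $i\ge1$ and every $A$. For any real $r$, Jensen's inequality and Theorem \ref{th:main}(i) give $\E e^{2rT_i}\le C_rj_i^{C_r}$. Hence
\[
\E e^{r\,\fh*\varrho_\delta(x)}\le C_r\sum_{i\ge0}\PP(J=i)^{1/2}\big(\E e^{2rT_i}\big)^{1/2}\le C_rm^{C_r}.
\]
So $e^{q\,\fh*\varrho_\delta(x)}$ is tempered. Together with \eqref{eq:hlocal}, this yields
\[
\big|L(\delta)^{-q^2/2}e^{q\,\fh*\varrho_\delta(x)}-D_m^q(x)\big|\le Cm^{-1/13}D^q_m(x)+\cN_m(x).
\]
Integrating against $|f|$ proves the first claim. For $q=1$, stationarity then gives $\E e^{\fh*\varrho_\delta(x)}\sim L(\delta)^{1/2}$, which proves the second.\qed

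\subsection{Proof of Theorem \ref{th:LIL}}
Let $\mathcal B_n$ be the union of the squares of level $n$ that are not good. Call a square $Q$ of level $m$ \emph{very good} if it is good and
\[
\sum_{n>m}M^q(Q\cap\mathcal B_n)\le\tfrac14M^q(Q)\qquad\text{for all }|q|\le q_0 .
\]
By \eqref{eq:local}, the variable $4^m\sum_{n>m}\sup_{|q|\le q_0}M^q(Q\cap\mathcal B_n)$ is negligible. Hence so is the indicator that $Q$ is not very good.

Call $x$ \emph{regular} if $Q_m(x)$ is very good for all large $m$. Fix a square $Q_0$ of level one. For every $s$,
\[
\E\sum_m\ \sum_{\substack{Q\subset Q_0\text{ of level }m\\\text{not very good}}}\Big(4^{-m}m^s+\sup_{|q|\le q_0}M^q(Q)\Big)<\infty .
\]
Almost surely, the irregular points therefore form a null set for every $\mathcal H_s$ and for every $M^q$ with $|q|\le q_0$. We fix such a realization. The rest of the argument is deterministic, so it applies to all $|q|\le q_0-1$ at once.

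If $2^{1-m}\le\delta\le2^{2-m}$, then $Q_m(x)\subset B(x,\delta)\subset9Q_m(x)$. At a regular point, \eqref{eq:good} gives
\begin{equation}\label{eq:balls}
\log\big(\delta^{-2}\cZ(B(x,\delta))\big)=\log u_m(x)+O(1).
\end{equation}
It thus suffices to study $X_m:=\log u_m-(q-\frac12)\ell_m$, where $\ell_m:=\log L_m$. For $|\lambda|\le1$, let
\[
F_m^\lambda(x):=\frac{M^{q+\lambda}(Q_m(x))}{M^q(Q_m(x))}.
\]
This is a positive martingale under $M^q(\cdot\mid Q_0)$, and its mean is bounded uniformly in $\lambda$. On good squares, it is within a factor $4$ of
\begin{equation}\label{eq:expmart}
D_m^{q+\lambda}/D_m^q=\exp\big(\lambda X_m-\lambda^2\ell_m/2\big).
\end{equation}

\emph{Upper bound.} Fix $\Theta>1$ and let $\lambda_i:=(2\Theta^{-i}\log i)^{1/2}$. By Doob's inequality and the Borel--Cantelli lemma, $M^q$-almost every $x$ satisfies $\sup_mF_m^{\pm\lambda_i}(x)\le i^\Theta$ for large $i$. For $\Theta^i\le\ell_m\le\Theta^{i+1}$, \eqref{eq:expmart} then gives $\lambda_i|X_m|\le2\Theta\log i+\log4$. Hence
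\[
|X_m|\le(\Theta+o(1))\sqrt{2\ell_m\log\log\ell_m},
\]
and we let $\Theta\downarrow1$.

\emph{Lower bound.} Fix a large $\Theta$, a small $\kappa>0$ and a sign. Let $m_i$ be the first level with $\ell_{m_i}\ge\Theta^i$. For large $i$, set
\[
\Delta:=\ell_{m_{i+1}}-\ell_{m_i},\qquad\xi:=X_{m_{i+1}}-X_{m_i},\qquad\lambda:=\pm\sqrt{2(1-2\kappa)\Delta^{-1}\log i}.
\]
Let $Q$ be a very good square of level $m_i$. Let $\mathsf P^\lambda$ be the law $M^{q+\lambda}(\cdot\mid Q)$ on its subsquares of level $m_{i+1}$. On good subsquares, \eqref{eq:good} shows that, up to a factor $16$,
\[
\frac{\dd\mathsf P^\lambda}{\dd\mathsf P^0}\approx e^{\lambda\xi-\lambda^2\Delta/2},\qquad
\frac{\dd\mathsf P^{(1\pm\kappa)\lambda}}{\dd\mathsf P^\lambda}\approx e^{\pm\kappa\lambda(\xi-\lambda\Delta)-\kappa^2\lambda^2\Delta/2}.
\]
By the second relation, the good subsquares with $|\xi-\lambda\Delta|>\kappa|\lambda|\Delta$ have total $\mathsf P^\lambda$-probability at most $32e^{-\kappa^2\lambda^2\Delta/2}$, which tends to $0$. Let $\mathcal A_i$ be the union of the other good subsquares. Since $Q$ is very good, $\mathsf P^\lambda(\mathcal A_i)\ge1/2$ for large $i$. The first relation then gives
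\[
\mathsf P^0(\mathcal A_i)\ge\tfrac1{32}\,e^{-(1+2\kappa)\lambda^2\Delta/2}=\tfrac1{32}\,i^{-(1-4\kappa^2)}.
\]
This is not summable. By L\'evy's conditional Borel--Cantelli lemma, $M^q$-almost every $x$ satisfies $\pm\xi\ge(1-\kappa)|\lambda|\Delta$ for infinitely many $i$. Using the upper bound for $X_{m_i}$, we obtain
\[
\limsup_{m\to\infty}\frac{\pm X_m}{\sqrt{2\ell_m\log\log\ell_m}}\ge(1-\kappa)\sqrt{(1-2\kappa)(1-\Theta^{-1})}-\Theta^{-1/2}.
\]
Let $\kappa\to0$ and $\Theta\to\infty$. Since $Q_0$ and $q_0$ can be taken in countable sets, the theorem follows.\qed

\subsection{Proof of Corollary \ref{cor:spectrum}}
Let $q:=a+\frac12$ and take $q_0\ge|q|+1$. Let $E$ be the set of regular points of $E_a\cap U$. By \eqref{eq:good} and \eqref{eq:balls}, every $x\in E$ satisfies
\[
M^q(Q_m(x))=4^{-m}m^{qa-\tau(q)+o(1)}=4^{-m}m^{q^2/2+o(1)}.
\]
By Theorem \ref{th:LIL}, $M^q(E)=M^q(U)>0$.

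We use the dyadic form of the density theorem of Rogers and Taylor \cite{RT}. For a Radon measure $M$, if $M(Q_m(x))/(4^{-m}m^s)\to\infty$ on $E$, then $\mathcal H_s(E)=0$. If this ratio tends to $0$ on $E$ and $M(E)>0$, then $\mathcal H_s(E)=\infty$. The first case applies for $s<q^2/2$ and the second for $s>q^2/2$. The irregular points are $\mathcal H_s$-null, which ends the proof.\qed

\section{Discussion and open questions}\label{sec:discussion}
\begin{enumerate}
\item We worked at a fixed time with flat data. It would be interesting to find an It\^o formula describing the evolution of $M^q$ in time.
\item For complex $q$, the normalization amplifies the errors in Proposition \ref{prop:mart} by a factor $m^{(\operatorname{Im}q)^2/2}$. What is the exact region in which the complex chaos exists?
\item Theorem \ref{th:LIL} suggests that an integral test of Kolmogorov type decides whether $\cZ$ is absolutely continuous or singular with respect to a given Hausdorff measure. We have not proved this.
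\item The Gaussian assumption is no restriction for the statements on $\cZ$, by universality. In Theorem \ref{th:polymer}, it enters through Lemma \ref{lem:neg}, and we expect that it can be removed.
\end{enumerate}

\appendix
\section{Second and negative moments}
Let $w_n:=\E[(\delta_0Z_n1)^2]$, which is non-decreasing in $n$.
\begin{lem}\label{lem:second}
For every signed measure $\nu$,
\[
\Var(\nu Z_t1)=\sigma^2\sum_{u=1}^tI_u(\nu)\,w_{t-u}.
\]
Under \eqref{CR}, we have $\sigma^2w_N\le C$. For $1\le n\le cN$, we have $(1-C\eps_n^2)b_n\le w_n\le b_n$.
\end{lem}
\begin{proof}
Expand $\nu Z_t1$ in the orthogonal monomials in $\eta$, and sort them by their first space-time point. This gives the formula.

The same expansion shows that $w_n$ is the mass of $[0,n]$ under the renewal measure of the weights $\sigma^2p_{2i}(0)\mathbf 1_{1\le i\le n}$. That measure has total mass $b_n$ and first moment $b_n^2\sigma^2\sum_{i\le n}ip_{2i}(0)\le Cnb_n\eps_n^2$. The two bounds on $w_n$ follow, the lower one by Markov's inequality.

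Finally, $w_N\le e^\lambda\sum_{k\ge0}(\sigma^2r)^k$ for $\lambda\ge1$, where
\[
r:=\sum_{i\ge1}e^{-\lambda i/N}p_{2i}(0)=\pi^{-1}\log(N/\lambda)+O(1).
\]
For a large fixed $\lambda$, \eqref{CR} gives $\sigma^{-2}-r\ge1$. Hence $\sigma^2w_N\le e^\lambda$.
\end{proof}

\begin{lem}[\cite{LX,CNZ}]\label{lem:neg}
Let $\nu$ be a probability measure and $Y=\nu Z_t1$. Then $\E Y^{-p}\le(\E Y^2)^{p(p+1)/2}$ for all $p>0$.
\end{lem}
\begin{proof}
Let $F$ be a convex function of a standard Gaussian vector, with all exponential moments finite. Chen's theorem \cite[Theorem 1]{Ch} states that $\Psi(q):=q^{-1}\log\E e^{qF}$, with $\Psi(0):=\E F$, is convex on $\R$. We apply it to $F=\log Y$, which is convex and Lipschitz in $\omega$. Since $\Psi(1)=0$, convexity gives $-\Psi(-p)\le(1+p)\Psi(2)$. This is the claim.
\end{proof}

\section{Random walk estimates}
For $n\ge1$, $x\in\Z^2$ and even $z\in\Z^2$, we have the standard bounds (see \cite[Chapter 2]{LL})
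\begin{equation}\label{eq:rw}
p_n(x)\le Cn^{-1}e^{-c|x|^2/n},\qquad0\le p_{2n}(0)-p_{2n}(z)\le C|z|^2/n^2 .
\end{equation}
Moreover, $p_{2n}(z)\ge c/n$ when $|z|_\infty^2\le2n$. Summing over $n$ gives
\begin{equation}\label{eq:kernels}
\sum_{u\ge1}\frac{p_{2u}(z)}{\sqrt u}\asymp\frac1{1+|z|},\qquad\sum_{u\le t}\Big(\frac tu\Big)^{1/4}p_{2u}(z)\le C\Big(\frac{\sqrt t}{1+|z|}\Big)^{1/2},
\end{equation}
and the second inequality can be reversed, with another constant, when $|z|_\infty<\sqrt t$. The two sums are the kernels of $\cE$ and $G_t$. For $\nu\ge0$ and $\theta>0$, the Cauchy--Schwarz inequality with respect to $\nu\otimes\nu$ then gives
\begin{equation}\label{eq:CS}
G_t(\theta\nu)\le C\,\nu(\theta^2)\,\big(\sqrt t\,\cE(\nu)\big)^{1/2}.
\end{equation}

\end{document}
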